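\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\BM}{d_{\mathcal{BM}}}

\begin{document}
\title[Dimension-free stability of the centroid inequality]
{The Busemann-Petty centroid inequality and its best dimension-free stability constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In [Trans. Amer. Math. Soc. 368, 2016] Ivaki proved that the planar Busemann-Petty centroid inequality is stable. Here we find the best stability estimate in the volume distance that holds in all dimensions at once. First, we prove that a convex body whose deficit $\eps$ is below an absolute constant is within relative volume distance $\sqrt{2\eps}$ of an ellipsoid. Both the exponent and the constant are optimal, and the optimal Banach-Mazur exponent $2/(n+3)$ follows without symmetry. Second, we show that the best constant in $\mathbb R^n$ for star-shaped sets of arbitrary deficit is $\frac12+\frac1{2n}+O(n^{-2})$, and we find the limit of the optimal remainder as $n\to\infty$. These results extend to $L_p$ centroid bodies. Third, in the plane we remove the smallness assumption and compute the exact constant as $\eps\to0$.
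\end{abstract}

\maketitle

\section{Introduction}
We work in $\mathbb R^n$, $n\ge2$, with unit ball $B$, Lebesgue measure $V$, and $\omega_n=V(B)$. A number $1\le p<\infty$ is fixed throughout. Let $\mathcal M^n$ be the family of measurable sets $K$ with $V(K)>0$ and $\int_K|x|^pdx<\infty$. Let $\mathcal S^n$ consist of those members that are star-shaped about the origin; it includes all convex bodies containing the origin.

The $L_p$ centroid body of $K\in\mathcal M^n$ has support function given by
\[h_{\Gamma_pK}^p(u)=\frac{c_{n,p}}{V(K)}\int_K|\langle u,x\rangle|^pdx,\]
where $c_{n,p}$ is chosen so that $\Gamma_pB=B$. Thus $\Gamma_1K$ is a fixed dilate of the classical centroid body. The Busemann-Petty centroid inequality says that the deficit
\[\eps(K):=\frac{V(\Gamma_pK)}{V(K)}-1\]
is non-negative and vanishes only for origin-centered ellipsoids. For convex bodies this is due to Petty \cite{P} when $p=1$ and to Lutwak, Yang and Zhang \cite{LYZ} when $p>1$; see also Campi and Gronchi \cite{CG}. We measure the distance to the equality cases by
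\[A(K):=\inf\left\{\frac{V(K\triangle E)}{V(K)}:\ E\text{ an origin-centered ellipsoid},\ V(E)=V(K)\right\}.\]
For convex bodies we also use the Banach-Mazur distance $\BM(K,B)$. This is the least $\lambda$ for which $E\subseteq K-x\subseteq\lambda E$ holds with some point $x$ and some origin-centered ellipsoid $E$.

For $n=2$ and $p=1$, Ivaki \cite[Theorem B]{I} used a centro-affine flow to prove $\BM(K,B)\le1+\gamma\eps(K)^{1/8}$ for small deficits, with exponent $1/4$ for origin-symmetric bodies. For $p=1$ and any $n$, the theorem of Ambrus and B\"or\"oczky on random simplices \cite[Theorem 4]{AB} gives the exponent $1/(n+3)$ for bodies with centroid at the origin, and $2/(n+3)$ for origin-symmetric ones. Nguyen \cite{N} for $p=1$, and Mar\'in Sola \cite{MS} for all $p$, obtained the exponent $1/(840(n+p))$ for origin-symmetric bodies. For the closely related Petty projection inequality, Lin and Wu \cite{LW} recently proved stability in the volume distance with the optimal exponent $1/2$. The constants in these results depend on the dimension, and none is claimed to be optimal.

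Our first theorem gives the optimal exponents, removes the dependence on $n$, and identifies the best constant.

\begin{thmA}
There exist $\eps_0,C>0$, depending only on $p$, such that the following holds for every $n\ge2$.
\begin{enumerate}
\item Let $p\le n+16$. If $K$ is a convex body in $\mathbb R^n$ or $K\in\mathcal S^n$, and $\eps(K)\le\eps_0$, then
\begin{equation}\label{e: main}
A(K)\le\sqrt{2\,\eps(K)}.
\end{equation}
\item Every $K\in\mathcal M^n$ satisfies $A(K)\le C\sqrt{\eps(K)}$.
\item Every convex body satisfies $1-\BM(K,B)^{-1}\le C\eps(K)^{2/(n+3)}$.
\end{enumerate}
The exponents are optimal in each dimension. The number $2$ in \eqref{e: main} cannot be replaced by a smaller number independent of $n$, even for origin-symmetric convex bodies and even if $\eps_0$ may depend on $n$.
\end{thmA}

For the classical centroid body, (1) covers all dimensions and $\eps_0$ is absolute. For large $p$ some restriction is necessary, see Remark \ref{rem: large p}. In the plane $\BM(K,B)\le2$, so (3) replaces both exponents of \cite{I} by $2/5$.

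In high dimensions the deficit need not be small. For $0\le a<2$ put
\[\mathcal V(a)=\min\left\{r\log\frac rs+(1-r)\log\frac{1-r}{1-s}:\ 0<s<1,\ r=s+\frac a2\le1\right\}.\]
This is Vajda's optimal bound \cite{V} in Pinsker's inequality between relative entropy and total variation. It is convex and increasing, and $\mathcal V(a)\ge a^2/2$.

\begin{thmB}
Let $\kappa_n$ be the largest constant such that $\eps(K)\ge\kappa_nA(K)^2$ for all $K\in\mathcal S^n$. Then, with $C$ depending only on $p$,
\[\frac12+\frac p{2n}-\frac C{n^2}\le\kappa_n\le\frac12+\frac p{2n}.\]
In particular, \eqref{e: main} holds on all of $\mathcal S^n$ when $n$ is large. Moreover, for $0<a<2$,
\begin{equation}\label{e: profile}
\lim_{n\to\infty}\ \inf\left\{\frac{V(\Gamma_pK)}{V(K)}:\ K\in\mathcal S^n,\ A(K)\ge a\right\}=e^{\mathcal V(a)}.
\end{equation}
\end{thmB}

The last theorem concerns the setting of \cite{I}.

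\begin{thmC}
Let $n=2$ and $p=1$. Then \eqref{e: main} holds for every $K\in\mathcal S^2$. Moreover, both among convex bodies and in $\mathcal S^2$,
\[\limsup_{\eps(K)\to0^+}\frac{A(K)^2}{\eps(K)}=\frac13+\frac4\pi.\]
\end{thmC}

The idea is to put $K$ in the position that minimizes $\int_K|x|^pdx$. The excess of this moment over that of the ball is a R\'enyi entropy, so it controls $A(K)^2$ by an inequality of Pinsker type. We must then show that the volume of $\Gamma_pK$ retains almost all of this excess. In a fixed dimension we use spherical harmonics, in the manner of Fuglede \cite{F} and of \cite{LW}. For uniformity in $n$, we bound the volume of a convex body from below by the $L^2$ norm of a Laplacian. We estimate that norm level by level with the Hardy-Littlewood-Sobolev inequality, and we treat the far part of $K$ by smoothing the kernel. Splitting a perturbation by size, and reaching the local regime by continuous symmetrization, are ideas taken from Christ \cite{C} and from Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}.

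Section \ref{sec: back} collects the results that we quote, and Section \ref{sec: basic} contains the general lemmas. In Section \ref{sec: local} we study sets close to the ball. Theorem A is proved in Section \ref{sec: stab}, and Theorems B and C in Section \ref{sec: large}.

\section{Background and notation}\label{sec: back}
The letters $c,C$ denote positive constants that depend only on $p$ and may change from line to line. We write
\[\alpha=1+\frac pn,\qquad |K|=\frac{V(K)}{\omega_n},\qquad \delta(K)=\log(1+\eps(K)).\]
The functionals $\delta$ and $A$ are $GL(n)$ invariant. Unless stated otherwise, integrals and norms refer to the uniform probability measure $\sigma$ on $\mathbb S^{n-1}$, and $\nabla,\Delta$ are the spherical gradient and Laplacian. The projection onto spherical harmonics of degree $k$ is $\pi_k$. For a unit vector $u$, the variable $y=\sqrt n\langle u,x\rangle$ has absolute moments of each fixed positive order bounded above and below uniformly in $n$. Its density is uniformly bounded on $[-1,1]$.

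Let $\Co\phi(u)$ be the multiple of $\int|\langle u,x\rangle|^p\phi(x)d\sigma(x)$ for which $\Co1=1$. By the Funk-Hecke formula, $\Co$ annihilates odd harmonics and multiplies those of even degree $k$ by
\[\lambda_k=\prod_{0\le j<k/2}\frac{p-2j}{n+p+2j}.\]
Put $r_k=\prod_{0\le j<k/2}\frac{2j+1}{n-1+2j}\le1$. For $p=1$ and even $k\ge2$ we have $(k-1)(k+n-1)|\lambda_k|=(n-1)r_k$. The products $\prod_{j<k/2}|p-2j|/|1-2j|$ are bounded in $k$. So for every $p$,
\begin{equation}\label{e: mult}
k(k+n-2)|\lambda_k|\le Cn\,r_k.
\end{equation}

For non-zero $g\ge0$ in $L^1$, let $Z(g)$ be the convex body with $h_{Z(g)}^p=\Co g$, and let $v(g)=|Z(g)|$. To $K\in\mathcal M^n$ we attach
\[f_K(u)=n\int_0^\infty1_K(ru)r^{n-1}dr,\qquad g_K(u)=(n+p)\int_0^\infty1_K(ru)r^{n+p-1}dr.\]
Then $g_K\ge f_K^\alpha$, with equality if $K\in\mathcal S^n$. In polar coordinates,
\begin{equation}\label{e: polar}
\int f_K=|K|,\qquad\int g_K=\frac\alpha{\omega_n}\int_K|x|^pdx,\qquad v(g_K)^{p/n}=|K|^\alpha e^{p\delta(K)/n}.
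\end{equation}
For $K,L\in\mathcal S^n$ we also have $|K\triangle L|=\|f_K-f_L\|_1$.

Lutwak's $L_p$ Minkowski inequality \cite{L2} states that $\frac1n\int h_L^ph_Z^{1-p}dS_Z\ge V(Z)^{1-p/n}V(L)^{p/n}$ for origin-symmetric convex bodies, with equality for $L=Z$. Here $S_Z$ is the surface area measure. Take $Z=Z(g)$ and $L=Z(g')$, and use Fubini's theorem. This gives an origin-symmetric convex body $M$, depending on $g$, such that
\begin{equation}\label{e: M}
\int\|x\|_M^p\,g'(x)\,d\sigma(x)\ge v(g')^{p/n}\quad\text{for all }g'\ge0,\text{ with equality for }g'=g.
\end{equation}
In particular $v^{p/n}$ is superadditive. The body $M$ is a dilate of the polar $L_p$ projection body of $Z(g)$, as in Lutwak's class reduction \cite{L1}.

We need three further theorems. The first is the sharp Hardy-Littlewood-Sobolev inequality on the sphere; here $(b)_k=b(b+1)\cdots(b+k-1)$. The second is used only for Theorem B, and the third only for Theorem C.

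\begin{thm}[Lieb \cite{Li}, Beckner \cite{Be}]
If $d=n-1$ and $m\ge2$, then
\begin{equation}\label{e: HLS}
\sum_{k\ge0}\frac{(d/m)_k}{(d-d/m)_k}\|\pi_k\phi\|_2^2\le\|\phi\|_{m/(m-1)}^2.
\end{equation}
\end{thm}

\begin{thm}[Klartag \cite{K}]
If $Y$ is uniformly distributed on a convex body in $\mathbb R^n$ and $F$ is $1$-Lipschitz, then, with an absolute constant $C$,
\begin{equation}\label{e: KLS}
\operatorname{Var}F(Y)\le C\log n\;\|\operatorname{Cov}Y\|_{\mathrm{op}}.
\end{equation}
\end{thm}

\begin{thm}[Croce and Henrot \cite{CH}]
If $u\in H^1(\mathbb S^1)$ and $\pi_0u=\pi_1u=0$, then
\begin{equation}\label{e: CH}
\|u\|_1^2\le\Big(\frac4\pi-1\Big)\int(u'^2-u^2)\,d\sigma.
\end{equation}
\end{thm}

\section{Basic properties of the deficit}\label{sec: basic}
Define the moment deficit, and for $0\le t\le1/2$ its trimmed version, by
\begin{align*}
D(K)&=\frac np\log\inf_{T\in SL(n)}\frac{\int g_{TK}}{|K|^\alpha},\\
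D_t(K)&=\inf\{D(K'):\ K'\subseteq K,\ |K'|=(1-t)|K|\}.
\end{align*}
These are non-negative and $GL(n)$ invariant, they vanish at $B$, and $D_0=D$. We call $K$ \emph{normalized} if $|K|=1$ and the first infimum is attained at the identity. This is the position of Lewis \cite{Le}.

A set with $|K|=1$ is normalized if and only if $\pi_2g_K=0$. Necessity follows by differentiating in $T$. Conversely, if $\pi_2g_K=0$ and $T\in SL(n)$ is positive definite, then
\[\int|Tx|^pg_K\ge\int\langle Tx,x\rangle^pg_K\ge\Big(\frac{\operatorname{tr}T}n\Big)^p\int g_K\ge\int g_K.\]
The inequalities of Urysohn and H\"older give $v(g)\le(\int g)^{n/p}$, so $\delta\le D$.

We give $\mathcal M^n$, modulo null sets, the metric $\int_{K\triangle L}(1+|x|^p)dx$. By \eqref{e: polar}, $\delta$ is continuous.

\begin{lemma}\label{lem: cont}
Each $D_t$ is continuous, and every $K\in\mathcal M^n$ has a normalized linear image. If $t>0$, then after a linear map $D_t(K)=D(K')$ for a normalized set of the form $K'=K\cap RB$.
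\end{lemma}
\begin{proof}
Let $m(K,T)$ be the minimum of $\int_{K'}|Tx|^pdx$ over $K'\subseteq K$ with $|K'|=(1-t)|K|$. For $t>0$ it is attained by intersecting $K$ with a sublevel set of $|Tx|$. Fix $K_0$.

We have $|Tx|\ge\|T\||\langle x,u\rangle|$ for some unit vector $u$, and sufficiently thin central slabs contain less than a quarter of the volume of $K_0$. Hence $m(K_0,T)/\|T\|^p$ has a positive lower bound, and $m(K_0,\cdot)$ attains its minimum on $SL(n)$.

A competitor for one of $K,K_0$ becomes a competitor for the other after a change on a subset of $K\cup K_0$ of volume $O(V(K\triangle K_0))$. So $|m(K,T)-m(K_0,T)|\le o(1)\|T\|^p$ as $K\to K_0$, uniformly in $T$. This proves continuity.
\end{proof}

The next lemma combines the sliding argument of \cite{BLL} with the shadow systems of \cite{CG}.

\begin{lemma}\label{lem: path}
Let $K\in\mathcal M^n$ and $\eta>0$. Then $K$ can be joined to an origin-centered ball by a continuous path on which $\delta<\delta(K)+\eta$. In particular $\delta\ge0$ on $\mathcal M^n$, and $D_t$ takes every value in $[0,D_t(K)]$ on this path.
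\end{lemma}
\begin{proof}
Small metric balls are path connected, since one set can be replaced by another on a moving half-space. Hence the path component $\mathcal U$ of $K$ in the open set $\{\delta<\delta(K)+\eta\}$ is open and relatively closed. It contains a bounded set. We claim that for bounded $L\in\mathcal U$, each Steiner symmetral $S_uL$ lies in $\mathcal U$ and satisfies $\delta(S_uL)\le\delta(L)$. This suffices, because suitable iterated symmetrals of $L$ converge in measure to a ball \cite{BLL}.

Since $S_u$ is an $L^1$ contraction, we may assume that $L$ is a finite union of parallel boxes with an edge in direction $u$. Let $b(x)$ be the $u$-coordinate of the midpoint of the maximal interval of $L$ through $x$ in direction $u$. Put $L_s=\{x-sb(x)u:x\in L\}$. Until two intervals collide, $h_{\Gamma_pL_s}(z)$ is a fixed multiple of
\[\Big(\int_L|\langle x,z\rangle-s\,b(x)\langle u,z\rangle|^pdx\Big)^{1/p}.\]
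For $0\le s\le2$ these are the support functions of a shadow system along $u$, whose volume is convex in $s$ \cite[Section 10.4]{S}. The bodies at $s=0$ and $s=2$ are reflections of each other. Hence $\delta(L_s)\le\delta(L)$. At a collision we merge the touching intervals and start again. After finitely many steps each line carries at most one interval, and then $s=1$ gives $S_uL$.
\end{proof}

\begin{lemma}\label{lem: volume}
Let $L$ be an origin-symmetric convex body and $F=h_L^p$. If $\int F\ge1$ and $\Delta F\in L^2$, then
\[|L|\ge\Big(\int F\Big)^{n/p}\big(1-C\|\Delta F\|_2^2\big).\]
\end{lemma}
\begin{proof}
By scaling, assume $F=1+w$ with $\int w=0$. Averaging $F$ over rotations with a smooth density preserves the hypotheses and does not increase $\|\Delta F\|_2$. So we may assume that $w$ is smooth. Then $|L|=\int G$, where
\begin{gather}
0\le G=h_L\det(\nabla^2h_L+h_LI)=(1+w)^{n/p}\det(I+X),\label{e: G}\\
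X=\frac{\nabla^2w}{p(1+w)}-\frac{(p-1)\nabla w\otimes\nabla w}{p^2(1+w)^2}.\nonumber
\end{gather}
Put $\zeta=n|w|+|\nabla w|+|\nabla^2w|+|\Delta w|$, with the Hilbert-Schmidt norm on matrices. We claim that
\begin{equation}\label{e: pointwise}
G\ge1+\frac{nw+\Delta w}p-C\zeta^2.
\end{equation}
If $\zeta\le1/10$, then $|X|\le2\zeta$ and $|\operatorname{tr}X-\Delta w/p|\le C\zeta^2$. In this case \eqref{e: pointwise} follows from $G\ge1+\log G$ and from $\log(1+s)\ge s-s^2$ for $|s|\le1/2$. If $\zeta>1/10$, the right side is at most $1+\zeta-C\zeta^2$, which is negative for $C\ge110$.

By the spectral gap and Bochner's formula, each of $(n-1)\|w\|_2$, $\|\nabla w\|_2$ and $\|\nabla^2w\|_2$ is at most $\|\Delta w\|_2$. Integrating \eqref{e: pointwise} finishes the proof.
\end{proof}

\begin{lemma}\label{lem: smooth}
Let $n\|\gamma\|_1\le a\le1$. There is a $C^2$ function $F$ on the sphere with
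\[\|F-\Co\gamma\|_\infty\le\frac{Ca^{3/2}}n,\qquad\|\Delta F\|_2\le Ca^{3/4},\qquad\|F\|_{C^2}\le C(n,p)\,a^{1/2}.\]
If $\gamma\ge0$, then $F\ge\Co\gamma$ and $F^{1/p}$ is a support function.
\end{lemma}
\begin{proof}
Assume $a>0$. The kernel of $\Co$ is a bounded multiple of $|y|^p$, where $y=\sqrt n\langle u,x\rangle$. Define $F$ by replacing $|y|^p$ with $\chi(y)=(y^2+a)^{p/2}$ if $p<2$, and by keeping $\chi(y)=|y|^p$ if $p\ge2$. Then $0\le\chi-|y|^p\le a^{1/2}$, which gives the first bound.

The Laplacian of $\chi(y)$ in $u$ is $(n-y^2)\chi''-(n-1)y\chi'$. We have $|y\chi'|\le p\chi$, and for $p<2$ also $|\chi''|\le C+C(y^2+a)^{-1/2}$. So this Laplacian has $L^2$ norm at most $Cna^{-1/4}$, and the kernel has $C^2$ norm at most $C(n,p)a^{-1/2}$. Minkowski's integral inequality gives the other two bounds. It also gives the last claim, because $\chi(y)^{1/p}$ is the support function of an ellipsoid or a segment.
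\end{proof}

\section{Behavior near the ball}\label{sec: local}
In this section $K$ is normalized, and we omit it from the notation. Thus $\int f=1$, $\int g=e^{pD/n}$, $\pi_2g=0$ and $v(g)=e^\delta$. Put
\[\hat D=\frac np\big(e^{pD/n}-1\big),\qquad\Phi(s)=\frac np\Big(s-1-\alpha(s^{1/\alpha}-1)\Big).\]
For bounded $D$ we have $D\le\hat D=D+O(D^2)$, uniformly in $n$. Since $g^{1/\alpha}\ge f$,
\begin{equation}\label{e: entropy}
\int\Phi(g)\le\hat D.
\end{equation}
The function $\Phi$ is convex and non-negative, with
\begin{equation}\label{e: Phi}
\Phi(1)=0,\qquad\Phi'(s)=\frac np\big(1-s^{-p/(n+p)}\big),\qquad\Phi''(s)=\frac1\alpha s^{1/\alpha-2}.
\end{equation}
Let $|K\triangle B|=2b$. Comparing $K\setminus B$ and $B\setminus K$ with the shells of the same volume adjacent to the unit sphere, we get
\begin{equation}\label{e: shell}
\frac pn\hat D=\frac\alpha{\omega_n}\int_{K\triangle B}\big||x|^p-1\big|dx\ge(1+b)^\alpha+(1-b)^\alpha-2\ge\frac{p}{2n}b^2.
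\end{equation}
Hence $A^2\le8\hat D$.

\subsection{A fixed dimension}
Let $\nu_k=k(k+n-2)+p-n$. Put $\beta_k=(n+p)p^{-2}\lambda_k^2\nu_k$ for even $k\ge4$, and $\beta_k=0$ for all other $k$. For even $k\ge4$ we have $\nu_{k+2}=\nu_k+2(n+2k)$ and
\[(n+2p)\nu_k\ge2(1+p)(k^2-2+p)\ge2(p-k)^2.\]
Since $(n+p+k)^2-(p-k)^2=(n+2p)(n+2k)$, this gives $\beta_{k+2}\le\beta_k$. So $\beta_4$ is the largest of the $\beta_k$, and by direct computation
\begin{equation}\label{e: gap}
\begin{split}
\alpha(1-\beta_4)&=\frac{(n+4)\big(n^2-8+(3n+8)p\big)}{n(n+p+2)^2}\\
&=1+\frac{-np^2+(n^2+16n+32)p-12n-32}{n(n+p+2)^2}.
\end{split}
\end{equation}
The first line shows that $\beta_4<1$. The last numerator is concave in $p$. It equals $n^2+3n$ at $p=1$ and $20n+480$ at $p=n+16$. Therefore
\begin{equation}\label{e: gap2}
\alpha(1-\beta_4)>1\qquad\text{for }1\le p\le n+16.
\end{equation}

\begin{proposition}\label{prop: fixed}
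Fix $n$. Let $\tau=D^{1/10}$ and $\phi=(g-1)1_{\{|g-1|\le\tau\}}$. As $D\to0^+$, uniformly over normalized sets,
\begin{equation}\label{e: expansion}
\delta=D-\frac1{2\alpha}\sum_k\beta_k\|\pi_k\phi\|_2^2+o(D),\qquad\frac1{2\alpha}\|\phi\|_2^2\le D+o(D).
\end{equation}
Hence $\delta\ge(1-\beta_4-o(1))D$. If $K\in\mathcal S^n$, then also
\begin{equation}\label{e: A local}
A\le\frac1\alpha\|\phi\|_1+o(\sqrt D),\qquad\delta\ge\Big(\frac\alpha2(1-\beta_4)-o(1)\Big)A^2.
\end{equation}
\end{proposition}
\begin{proof}
The bound on $\|\phi\|_2$ follows from \eqref{e: entropy} and $\Phi''(1)=1/\alpha$. By convexity, $\Phi(s)\ge c\tau|s-1|$ for $|s-1|\ge\tau$. So $\gamma=g-1-\phi$ satisfies $\|\gamma\|_1=O(D^{9/10})$. Take $F$ from Lemma \ref{lem: smooth} and put $F_0=1+\Co\phi+F$. Then
\[\|F_0-\Co g\|_\infty=o(D),\qquad\|\Delta F\|_2=o(\sqrt D),\qquad\|F\|_{C^2}=o(1).\]
The $p$-homogeneous extensions of $\tau\pm\Co\phi=\Co(\tau\pm\phi)$ are convex, so $\|\Co\phi\|_{C^{1,1}}=O(\tau)$. Thus $F_0\to1$ in $C^{1,1}$. It follows that $F_0=h_L^p$ for a convex body $L$, and that $\delta=\log|L|+o(D)$.

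Write $F_0=(1+w)\int F_0$. Then $\frac np\log\int F_0=D+o(D)$. Expanding \eqref{e: G} to second order and integrating by parts, we obtain
\[\delta=D-\frac n{2p^2}\int\big(|\nabla w|^2+(p-n)w^2\big)+o\big(D+\|w\|_{H^2}^2\big).\]
By \eqref{e: mult}, the function $\sum_{k\ge4}\lambda_k\pi_k\phi$, summed over even $k$, has $H^2$ norm $O(\sqrt D)$. Since $\pi_2\phi=-\pi_2\gamma$, it differs from $w$ by $o(\sqrt D)$ in $H^2$. This proves \eqref{e: expansion}.

If $K\in\mathcal S^n$, then $A\le\|g^{1/\alpha}-1\|_1\le(1/\alpha+o(1))\|\phi\|_1+\|\gamma\|_1$. Together with \eqref{e: expansion}, this gives \eqref{e: A local}.
\end{proof}

\begin{corollary}\label{cor: examples}
Let $u\ne0$ be a smooth function of mean zero that is invariant under signed permutations of the coordinates. For small $s>0$, the body $K_s$ with radial function $(1+su)^{1/n}$ is convex and origin-symmetric, and
\begin{equation}\label{e: examples}
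\lim_{s\to0}\frac{\eps(K_s)}{A(K_s)^2}=\frac\alpha2\cdot\frac{\sum_k(1-\beta_k)\|\pi_ku\|_2^2}{\|u\|_1^2}.
\end{equation}
The infimum of these limits is at most $\alpha/2$.
\end{corollary}
\begin{proof}
Convexity follows from $C^2$ closeness to $B$. The only invariant harmonic of degree two is zero, so $K_s$ is normalized. We have $D=\frac\alpha2s^2\|u\|_2^2+O(s^3)$ and $\phi=\alpha su+O(s^2)$. Thus \eqref{e: expansion} gives the numerator.

If an origin-centered ellipsoid $E$ with $|E|=1$ is closer to $K_s$ than $B$ is, then $|E\triangle B|=O(s)$. Hence $f_E=1+Y+O(s^2)$ with a harmonic $Y$ of degree two. Averaging over the group shows that $\|su-Y\|_1\ge s\|u\|_1$. So $A(K_s)=s\|u\|_1+O(s^2)$.

For the last claim, let $u$ approximate in $L^2$ an invariant function of mean zero with values $\pm1$.
\end{proof}

\begin{remark}\label{rem: large p}
Fix $n$ and an invariant harmonic $u$ of degree four. By \eqref{e: gap}, the limit \eqref{e: examples} tends to zero as $p\to\infty$. So \eqref{e: main} fails when $p$ is large compared with $n$.
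\end{remark}

\subsection{High dimensions}
By \eqref{e: Phi}, for $s\ge e^2$ we have
\begin{equation}\label{e: growth}
\Phi(s)\ge\frac s2\Phi'\Big(\frac s2\Big)\ge c_0\,s\min\{\log s,n\},
\end{equation}
where $c_0>0$ depends only on $p$. Fix $m_0=\max\{4,10/c_0\}$, and define
\[\Xi=\int_{\{g>e^{m_0}\}}\Phi(g)\le\hat D,\qquad N(\phi)=\Big(\sum_{k\ge4}\|\Delta\Co\pi_k\phi\|_2^2\Big)^{1/2}.\]

\begin{lemma}\label{lem: levels}
If $m_0\le\ell\le n-1$, then
\[N\big(\min\{g,e^\ell\}\big)\le\frac Cn\Big(\hat D^{1/2}+\ell\,\big(\Xi^{3/4}+\Xi\big)\Big).\]
\end{lemma}
\begin{proof}
Let $d=n-1$, $2\le m\le d$ and $b=d/m\ge1$. Since $\frac{2j+1}{d+2j}\le\frac{2j+2}{d+2j+1}$, we have $r_k^2\le k!/(d)_k$. For $k\ge4$ we also have $(b)_k/k!\ge b^4/24$. Hence $r_k^2\le24b^{-4}(b)_k/(d-b)_k$. Now \eqref{e: mult} and \eqref{e: HLS} give
\begin{equation}\label{e: N}
N(\phi)\le\frac{Cm^2}n\|\phi\|_{m/(m-1)}.
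\end{equation}

Let $\tilde g=\min\{g,e^\ell\}$. With $m$ running over the numbers $2^jm_0<\ell$, $j\ge0$, write
\[\tilde g-1=\big(\min\{g,e^{m_0}\}-1\big)+\sum_m\phi_m,\qquad\phi_m=(\tilde g-e^{m_0})1_{\{e^m<\tilde g\le e^{2m}\}}.\]
The square of the first term is at most $C\Phi(g)$. By \eqref{e: N} with $m=2$, it contributes at most $C\hat D^{1/2}/n$. By \eqref{e: growth}, $\|\phi_m\|_1\le C\Xi/m$. Therefore
\[\|\phi_m\|_{m/(m-1)}\le\|\phi_m\|_\infty^{1/m}\|\phi_m\|_1^{1-1/m}\le\frac Cm\big(\Xi^{3/4}+\Xi\big).\]
Apply \eqref{e: N} and sum over $m$, using $\sum m\le2\ell$.
\end{proof}

\begin{proposition}\label{prop: high}
There exist $n_0$ and $d_0>0$, depending only on $p$, such that $\eps\ge D/4$ whenever $n\ge n_0$ and $D\le d_0$. If in addition $K\in\mathcal S^n$, then
\[\eps\ge\Big(1-\frac C{n^2}\Big)\frac\alpha2A^2\ge\frac12A^2.\]
\end{proposition}
\begin{proof}
Take $n_0\ge\max\{2p,m_0+1\}$. Write $g=\tilde g+\gamma$ with $\tilde g=\min\{g,e^{n-1}\}$. By \eqref{e: growth}, $n\|\gamma\|_1\le a:=C\Xi$, and $a\le1$ if $d_0$ is small. Take $F$ from Lemma \ref{lem: smooth}, and define a convex body $L$ by $h_L^p=F_0:=\Co\tilde g+F$.

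The kernel of $\Co$ has $L^2$ norm at most $C$ in each variable. Hence $\|\Co\gamma\|_2\le Ca/n$, and
\[\Co g\ge1-C\|(1-g)_+\|_2\ge1-C\hat D^{1/2}\ge\tfrac12.\]
It follows that $\Co g\le F_0\le(1+Ca^{3/2}/n)\Co g$. Thus $v(g)\ge(1-Ca^{3/2})|L|$ and $\int F_0\ge e^{pD/n}$. Since $\pi_2\tilde g=-\pi_2\gamma$, Lemma \ref{lem: levels} gives
\[\|\Delta F_0\|_2\le N(\tilde g)+2n\|\Co\gamma\|_2+\|\Delta F\|_2\le\frac{C\hat D^{1/2}}n+C\Xi^{3/4}.\]
By Lemma \ref{lem: volume},
\[1+\eps\ge e^D\Big(1-\frac{C\hat D}{n^2}-C\Xi^{3/2}\Big).\]
As $p\le n$, we have $e^D\ge1+\hat D$. So for large $n_0$ and small $d_0$,
\begin{equation}\label{e: high}
\eps\ge\Big(1-\frac C{n^2}\Big)\Big(\hat D-\frac\Xi2\Big)\ge\frac D4.
\end{equation}

Now let $K\in\mathcal S^n$, so that $g=f^\alpha$ with $1<\alpha\le3/2$. We follow the usual proof of Pinsker's inequality (see \cite{G}), but keep the surplus where $g$ is large. Put $\mu=1+(2-\alpha)(f-1)/3$. Then $\int\mu=1$ and $\mu\ge f/6$. Taylor's formula and the inequalities of Jensen and Bernoulli give
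\[\Phi(f^\alpha)=\frac\alpha2(f-1)^2\int_0^12(1-s)\big(1+s(f-1)\big)^{\alpha-2}ds\ge\frac\alpha2\frac{(f-1)^2}\mu.\]
On $\{g>e^{m_0}\}$ the right side is at most $5g$, and $5g\le\Phi(g)/2$ there by the choice of $m_0$. Hence, by the Cauchy-Schwarz inequality,
\[\hat D-\frac\Xi2\ge\frac\alpha2\int\frac{(f-1)^2}\mu\ge\frac\alpha2\|f-1\|_1^2\ge\frac\alpha2A^2.\]
Insert this in \eqref{e: high}, and note that $(1-C/n^2)(1+p/n)\ge1$ for large $n$.
\end{proof}

\section{Stability of the Busemann-Petty centroid inequality}\label{sec: stab}
We first show that a small deficit places a set in the range of Section \ref{sec: local}, uniformly in $n$.

\begin{lemma}\label{lem: global}
There is $\eps_0>0$, depending only on $p$, such that $D(K)\le C\eps(K)$ for all $n\ge2$ and all $K\in\mathcal M^n$ with $\eps(K)\le\eps_0$.
\end{lemma}
\begin{proof}
Use Proposition \ref{prop: high} for $n\ge n_0$, and Proposition \ref{prop: fixed} in the finitely many other dimensions. This gives $c_1,d_1>0$, depending only on $p$, such that $\delta\ge c_1D$ whenever $D\le d_1$. If $D(K)>d_1$, each path in Lemma \ref{lem: path} contains a set with $D=d_1$. Hence $\delta(K)\ge c_1d_1$. So any $\eps_0<c_1d_1$ will do.
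\end{proof}

\subsection{Proof of Theorem A}
We may assume that $K$ is normalized. The left sides in (2) and (3) are at most $2$, so we may also assume $\eps(K)\le\eps_0$. Then $\hat D\le C\eps(K)$ by Lemma \ref{lem: global}, and (2) follows from \eqref{e: shell}.

Let $K\in\mathcal S^n$. For $n\ge n_0$, (1) follows from Proposition \ref{prop: high}. For the finitely many $n<n_0$ it follows from \eqref{e: A local} and the strict inequality \eqref{e: gap2}. In both cases we decrease $\eps_0$ as needed. A convex body that does not contain the origin lies in a half-space bounded by a hyperplane through the origin, so it has $A\ge1$. By (2), this is impossible for small $\eps_0$. This proves (1).

For (3), put $s=\min\{1,\|h_K-1\|_\infty\}$, assume $s>0$, and write $x=(x_1,x')$. Up to a rotation, there are two cases.

Suppose first that $h_K(e_1)\le1-r$, where $r=s/10$. Then the cylinder
\[\{1-r<x_1<1-r/2,\ |x'|\le\sqrt r/2\}\]
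misses $K$, and $|x|\le1-r/4$ on it.

Otherwise $K\supseteq(1-s/10)B$ and $(1+s)e_1\in K$. Then $K$ contains the disk $\{x_1=1-s,\ |x'|\le\sqrt s/2\}$. By convexity it contains the cylinder
\[\{1+s/2\le x_1\le1+3s/4,\ |x'|\le\sqrt s/16\},\]
on which $|x|\ge1+s/2$.

Since $\omega_{n-1}\ge\omega_n/2$, in both cases \eqref{e: shell} gives
\[(cs)^{(n+3)/2}\le\frac1{\omega_n}\int_{K\triangle B}\big||x|^p-1\big|dx\le\hat D\le C\eps(K).\]
If $s<1$, then $(1-s)B\subseteq K\subseteq(1+s)B$. So always $1-\BM(K,B)^{-1}\le2s$, and (3) follows.

Corollary \ref{cor: examples} shows that the exponent $1/2$ is optimal. Since $\alpha\to1$ as $n\to\infty$, it also shows that the constant $2$ is optimal.

For the exponent in (3), fix $n$ and let $L_s=B\cap\{|x_1|\le1-s\}$ with $s\to0$. Its radial function differs from $1$ by at most $s$, and only on two caps of radius $O(\sqrt s)$. Hence $\delta(L_s)\le D(L_s)=O(s^{(n+3)/2})$. Suppose that $E\subseteq L_s\subseteq(1+s/2)E$ for an origin-centered ellipsoid $E$. The radial function of $E$ is then $1+O(s)$, so its Lipschitz constant is $O(s)$. Yet it must rise from at most $1-s$ to at least $1-s/2$ along an arc of length $O(\sqrt s)$, which is impossible. As $L_s$ is origin-symmetric, we conclude that $\BM(L_s,B)\ge1+s/2$ for small $s$. \qed

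\section{Large deficits and the plane}\label{sec: large}
To pass beyond small deficits we discard a small fixed part of the set, and show that the rest lies in a ball of radius $1+o(1)$.

\begin{proposition}\label{prop: trimmed}
Fix $0<t\le1/2$ and $\Lambda>0$. As $n\to\infty$, uniformly over $K\in\mathcal M^n$ with $\delta(K)\le\Lambda$,
\begin{equation}\label{e: trimmed}
\delta(K)\ge(1-t)D_t(K)+t\log t+(1-t)\log(1-t)-o(1).
\end{equation}
\end{proposition}
\begin{proof}
The constants $C_1,C_2$ below depend on $t$ and $\Lambda$. Assume first that $D_t(K)\le\Lambda$ as well. Let $K'=K\cap RB$ be as in Lemma \ref{lem: cont}, so that $1\le|K|\le2$ and $|K\setminus K'|\ge t$. Let $M$ be the body in \eqref{e: M} for $g=g_K$. The choice $g'=g_M$ gives $|M|\ge|M|^\alpha e^{p\delta(M)/n}$, and so $|M|\le1$.

Let $(L,Q)$ be either $(K,M)$ or $(K',B)$. Let $X$ be uniform on $L$, and put $\xi=n\log\|X\|_Q$. In both cases
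\[\mathbb E\|X\|_Q^p=\frac1{\alpha|L|}\int\|x\|_Q^p\,g_L\le(2e^\Lambda)^{p/n}.\]
So $\mathbb E\xi\le\Lambda+1$ by Jensen's inequality. Since $|Q|\le|L|$, we have $\mathbb P(\xi\le-r)\le e^{-r}$ for $r>0$. Hence $\mathbb E\xi_+\le\Lambda+2$. With $s=4(\Lambda+2)/t$, Markov's inequality gives
\[|K\setminus e^{s/n}M|\le t/2,\qquad|K'\setminus e^{s/n}B|\le t/2.\]
In particular, the set $W=e^{s/n}(M\cap B)$ has $|W|\ge1/2$. If $Y$ is uniform on $e^{s/n}M$, then
\begin{equation}\label{e: two events}
\mathbb P(|Y|\ge R)\ge\tfrac t2e^{-s},\qquad\mathbb P(|Y|\le e^{s/n})\ge\tfrac12e^{-s}.
\end{equation}

Let $u$ be a unit vector. By Chebyshev's inequality on $e^{s/n}B$, we have $|W\cap\{|\langle x,u\rangle|>C_1/\sqrt n\}|\le1/4$ for a suitable $C_1$. So $\mathbb P(|\langle Y,u\rangle|\le C_1/\sqrt n)\ge e^{-s}/4$. A log-concave density on the line is bounded by the reciprocal of its standard deviation. Therefore $\|\operatorname{Cov}Y\|_{\mathrm{op}}\le C_2/n$. By \eqref{e: KLS}, $\operatorname{Var}|Y|\to0$, and \eqref{e: two events} forces $R\le1+o(1)$.

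Thus $g_{K'}\le R^{n+p}\le e^\ell$ with $m_0\le\ell=o(n)$. Lemma \ref{lem: levels} gives $\|\Delta\Co g_{K'}\|_2=N(g_{K'})=o(1)$. By Lemma \ref{lem: volume}, $\delta(K')\ge D(K')-o(1)=D_t(K)-o(1)$. Since $v^{p/n}$ is superadditive and $\delta(K\setminus K')\ge0$, \eqref{e: polar} gives
\[e^{p\delta(K)/n}\ge(1-t)\big((1-t)e^{\delta(K')}\big)^{p/n}+t\cdot t^{p/n}.\]
Now \eqref{e: trimmed} follows from the concavity of the logarithm.

In general, put $\Lambda'=2\Lambda+6$. If $D_t(K)\le\Lambda'$, we apply the case just proved with $\Lambda'$. If $D_t(K)>\Lambda'$, Lemma \ref{lem: path} gives a set with $D_t=\Lambda'$ and $\delta\le\Lambda+1$. For that set, \eqref{e: trimmed} implies $\Lambda+1\ge\Lambda+3-\log2-o(1)$. This is false for large $n$.
\end{proof}

\subsection{Proof of Theorem B}
Let $K\in\mathcal S^n$ with $A(K)\ge a$, and let $0<t<\min\{a,1\}/2$. The set $K'$ of Lemma \ref{lem: cont} is star-shaped. Dilating a comparison ellipsoid shows that $A(K')\ge A(K)-2t$. With $f=f_{K'}$, Jensen's inequality gives
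\[D_t(K)=\frac np\log\int f^{1+p/n}\ge\int f\log f\ge\mathcal V(\|f-1\|_1)\ge\mathcal V(a-2t).\]
In the middle step it is applied separately on $\{f>1\}$ and on its complement. We may assume $\delta(K)\le\mathcal V(a)$. Apply Proposition \ref{prop: trimmed}, and let first $n\to\infty$ and then $t\to0$. This proves the lower bound in \eqref{e: profile}.

For the upper bound, let $a<a'<2$ and let $r,s$ attain $\mathcal V(a')$. Fix $n$, and choose sets $U_j\subset\mathbb S^{n-1}$ with $\sigma(U_j)=s$ and $1_{U_j}\to s$ weakly in $L^2$. Define $K_j\in\mathcal S^n$ by letting $f_{K_j}$ equal $f_+=r/s$ on $U_j$ and $f_-=(1-r)/(1-s)$ elsewhere. Then $|K_j|=1$, and $\Co g_{K_j}$ converges uniformly to a constant. So
\[\lim_{j\to\infty}\delta(K_j)=\frac np\log\big(sf_+^\alpha+(1-s)f_-^\alpha\big).\]
The right side tends to $\mathcal V(a')$ as $n\to\infty$.

Let $E_j$ be origin-centered ellipsoids with $|E_j|=1$. Along a subsequence on which they converge, $|K_j\triangle E_j|\ge2\int_{U_j}(f_{K_j}-f_{E_j})\to a'$. Along a subsequence on which they degenerate, $|K_j\triangle E_j|\to2$, because the $K_j$ are uniformly bounded. Thus $A(K_j)\ge a$ for large $j$. Letting $a'\to a$ proves \eqref{e: profile}.

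Corollary \ref{cor: examples} gives $\kappa_n\le\alpha/2$. For the lower bound on $\kappa_n$ we may assume that $n$ is large. Sets with $\eps(K)\le\eps_0$ are covered by Lemma \ref{lem: global} and Proposition \ref{prop: high}. Suppose that for infinitely many $n$ there is $K_n\in\mathcal S^n$ with $\eps_0<\eps(K_n)<\frac\alpha2A(K_n)^2$. Along a subsequence, $A(K_n)\to a\in(0,2]$. Applying \eqref{e: profile} to numbers that increase to $a$, we get $e^{a^2/2}-1\le a^2/2$, a contradiction. \qed

\subsection{Proof of Theorem C}
Let $K\in\mathcal S^2$ be normalized, so that $g=f^{3/2}$. Put $m=\int g$ and $H(\theta)=\Co g(\theta+\pi/2)/m=1+w(\theta)$. Let $\sum'$ denote summation over even $k\ge4$. Then
\[w=-\frac1m{\sum}'\frac{\pi_kg}{k^2-1},\qquad v(g)=m^2(1-s^2),\qquad\int gH=m(1-s^2),\]
where $0\le s<1$ is given by $s^2=\sum'(k^2-1)\|\pi_kw\|_2^2$. Clearly $\|w\|_2^2\le s^2/15$. Since $\sum'2/(k^2-1)=1/3$, we also have $\|w\|_\infty^2\le s^2/3$. These two bounds give
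\[\operatorname{Var}(w^2)\le\|w\|_2^2\Big(\frac{s^2}3-\|w\|_2^2\Big)\le\Big(\frac{2s^2}{15}\Big)^2.\]
From $|\sin|\ge\sin^2$ and $\pi_2g=0$ we get $H\ge\pi/4$. Therefore
\[H^{-2}=1-2w+\frac{1+2H}{H^2}w^2\le1-2w+4.2\,w^2.\]

Let $a=\|f-1\|_1\ge A(K)$. Let $\psi=1$ on $\{f>1\}$ and $\psi=-1$ elsewhere, and let $b=\int\psi$. For $0\le\lambda\le1/3$ put $z=1+\lambda(\psi-b)>0$. Then $\int zf=1+\lambda a$. H\"older's inequality gives $(\int zf)^3\le(\int gH)^2\int z^3H^{-2}$, that is,
\begin{equation}\label{e: J}
v(g)\ge\frac{(1+\lambda a)^3}J,\qquad J:=(1-s^2)\int z^3H^{-2}.
\end{equation}
The mean of $z^3$ and its standard deviation $S$ satisfy
\begin{gather*}
\int z^3=1+\lambda^2(1-b^2)(3-2\lambda b)\le P:=1+3.04\lambda^2,\\
S=\lambda\sqrt{1-b^2}\,\big(3(1-\lambda b)^2+\lambda^2\big)\le\lambda\big(3e^{2\lambda^2}+\lambda^2\big)\le3\lambda P.
\end{gather*}
By the Cauchy-Schwarz inequality, $|\int z^3w|\le Ss/\sqrt{15}$ and $\int z^3w^2\le(P+2S)s^2/15$. Also $(1-s^2)(0.52+0.56s)\le0.64$ on $[0,1]$. Hence
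\begin{align*}
J&\le(1-s^2)\big(P(1+0.28s^2)+Ss(0.52+0.56s)\big)\\
&\le P\,(1-0.72s^2+1.92\lambda s)\le(1+3.04\lambda^2)(1+1.28\lambda^2).
\end{align*}

If $a\le1$, take $\lambda=a/3$. Since $3.04+1.28+4.5<9$, the arithmetic-geometric mean inequality gives $J(1+a^2/2)\le(1+3\lambda^2)^3=(1+\lambda a)^3$.

If $1\le a\le2$, take $\lambda=1/3$, so that $J\le1.53$. The function $(1+a/3)^3-1.53(1+a^2/2)$ is concave on $[1,2]$ and positive at both ends.

In both cases \eqref{e: J} gives $v(g)\ge1+a^2/2$, which proves \eqref{e: main}.

We turn to the limit. Here $\alpha=3/2$, and $(1-\beta_k)^{-1}=1+3/(k^2-4)$ for even $k\ge4$. Let $\psi$ now be any function with $|\psi|\le1$. Put $\tilde\psi(\theta)=\frac12(\psi(\theta/2)+\psi(\theta/2+\pi))$ and $u=\sum_{j\ge2}\pi_j\tilde\psi/(j^2-1)$. Then
\[{\sum}'\frac{4\|\pi_k\psi\|_2^2}{k^2-4}=\int(u'^2-u^2)=\int u\tilde\psi\le\|u\|_1.\]
By \eqref{e: CH}, the left side is at most $4/\pi-1$. Therefore
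\begin{equation}\label{e: dual}
\sum_k\frac{\|\pi_k\psi\|_2^2}{1-\beta_k}\le\Theta:=\frac14+\frac3\pi.
\end{equation}
Equality holds for $\psi_0=\operatorname{sign}\cos4\theta$, since $\sum_{j\ \mathrm{odd}}\frac8{\pi^2j^2(4j^2-1)}=\frac4\pi-1$.

Let $\eps(K)\to0$, so that $D=O(\delta)$ by Lemma \ref{lem: global}. Let $\phi$ be as in Proposition \ref{prop: fixed}. Take $\psi=\operatorname{sign}\phi$ in \eqref{e: dual}, and use the Cauchy-Schwarz inequality and \eqref{e: expansion}. This gives
\[\|\phi\|_1^2\le\Theta\sum_k(1-\beta_k)\|\pi_k\phi\|_2^2\le(2\alpha\Theta+o(1))\delta.\]
By \eqref{e: A local}, $A^2\le(2\Theta/\alpha+o(1))\eps$, and $2\Theta/\alpha=\frac13+\frac4\pi$. This covers convex bodies too, since those of small deficit contain the origin.

Conversely, the function $u_0=\sum_k\pi_k\psi_0/(1-\beta_k)$ satisfies $\sum_k(1-\beta_k)\|\pi_ku_0\|_2^2=\Theta$ and $\|u_0\|_1\ge\int u_0\psi_0=\Theta$. Corollary \ref{cor: examples}, applied to the partial sums of $u_0$, shows that the constant is approached by convex bodies. \qed

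\begin{remark}
For $p=1$, Theorems B and C prove \eqref{e: main} on all of $\mathcal S^n$ when $n=2$ and when $n$ is large. In the finitely many remaining dimensions we have proved it only for $\eps(K)\le\eps_0$, and we do not know whether this assumption can be dropped there. The optimal dependence on $p$ of the constant in Theorem A(2) is also left open.
\end{remark}

\end{document}
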